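\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[left=2cm,right=2cm,top=2cm,bottom=2cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IQbar}{\overline{\mathbb{Q}}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\UA}{\mathfrak{A}}
\newcommand{\hh}{\hat{h}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\sm}{\mathrm{sm}}

\title{Abelian Points in Families of Abelian Varieties}
\author{Claude}
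\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the relative Bogomolov conjecture for points defined over the maximal abelian extension of a number field. The result is uniform among number fields of bounded degree. For families without isotrivial factor, it holds in one more dimension than the conjecture allows. The same method extends Silverman's specialization theorem from number fields to their maximal abelian extensions.
\end{abstract}

\maketitle

\section{Introduction}

Abelian extensions of a number field contain few points of small height. This was proven for the multiplicative group by Amoroso, Dvornicich and Zannier \cite{AD, AZ1}, for abelian varieties by Baker and Silverman \cite{BS}, and recently for rational self-maps of the projective line by Ferraguti and Pagano \cite{FP}. In each of these results, the group or the dynamical system is fixed. Here we consider a family of abelian varieties and let the fiber vary together with the point. The field of definition of the fiber then has unbounded degree, so that the estimates for a single abelian variety give no information.

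We fix an embedding $\IQbar \subset \IC$ and write $K^{\ab}$ for the maximal abelian extension of a number field $K$. Let $d$ be a positive integer. We call an algebraic point $z$ of a $K$-variety \emph{$d$-abelian} if there is an extension $K'/K$ such that
\begin{equation*}
[K':K] \leq d \quad \text{and} \quad [(K')^{\ab}(z):(K')^{\ab}] \leq d.
\end{equation*}
The field $K'$ may depend on $z$. The $1$-abelian points are just the $K^{\ab}$-rational ones.

Let $A \rightarrow S$ be an abelian scheme of relative dimension $g \geq 1$ over a $K$-variety. We denote by $\hh: A(\IQbar) \rightarrow \IR_{\geq 0}$ the fiberwise N\'eron--Tate height attached to a symmetric, relatively ample line bundle. Let $X \subset A$ be a geometrically irreducible closed subvariety dominating $S$. We say that $X$ is \emph{generating} if $\bigcup_{m \geq 1} [m]X$ is Zariski dense in $A$. It has \emph{finite stabilizer} if this is true for the irreducible components of its geometric generic fiber. It is \emph{non-degenerate} if the Betti map has rank $2 \dim X$ at some point of $X$. Finally, $A$ has \emph{no isotrivial factor} if no non-zero abelian subvariety of its geometric generic fiber can be defined over $\IQbar$.

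Our basic result concerns the universal principally polarized abelian variety $\UA_g$ with level $3$ structure (see Section \ref{subsection::universal}). For a subvariety $X \subset \UA_g$, the above terms refer to the restriction of $\UA_g$ to the image of $X$ in the moduli space.

\begin{theorem} \label{theorem::main}
Let $X \subset \UA_g$ be a generating, non-degenerate subvariety with finite stabilizer. For each $d \geq 1$, there exists some $\varepsilon>0$ such that the $d$-abelian points $z \in X(\IQbar)$ with $\hh(z)<\varepsilon$ are not Zariski dense in $X$.
\end{theorem}

The condition on the stabilizer cannot be dropped. Indeed, all torsion points of a CM abelian variety are defined over the maximal abelian extension of one number field.

The first application is to the relative Bogomolov conjecture. This conjecture was formulated by Dimitrov, Gao and Habegger \cite{DGH}, extending a conjecture of Zhang \cite{Zhang2} on sections of one-parameter families. It predicts that the points of small height on a generating subvariety $X$ are not Zariski dense if $\dim X<g$. We prove this for abelian points, without any restriction on the family or on $X$.

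\begin{theorem} \label{theorem::bogomolov}
Let $X$ be a generating subvariety of an abelian scheme $A \rightarrow S$ of relative dimension $g \geq 1$. Assume that
\begin{enumerate}
\item $\dim X<g$, or
\item $\dim X = g$ and $A$ has no isotrivial factor.
\end{enumerate}
For each $d \geq 1$, there exists some $\varepsilon>0$ such that the $d$-abelian points $z \in X(\IQbar)$ with $\hh(z)<\varepsilon$ are not Zariski dense in $X$.
\end{theorem}

For arbitrary algebraic points, the conjecture is known for constant families by Ullmo \cite{Ullmo} and Zhang \cite{Zhang1}, and for fibered products of elliptic curves by DeMarco and Mavraki \cite{DM1} and K\"uhne \cite{Kuehne2}. Its restriction to torsion points is a theorem of Gao and Habegger \cite{GH}. We do not prove the conjecture for arbitrary algebraic points. On the other hand, case (2) lies outside the scope of the conjecture and is false over $\IQbar$, even for torsion points on a section of an elliptic surface.

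The second application is to specialization. Let $S$ be a curve, let $h$ be a Weil height attached to a divisor of degree one on its smooth completion, and write $\hh_{\mathrm{gen}}$ for the N\'eron--Tate height on the generic fiber of $A$. Silverman \cite{Silverman} showed that the parameters at which independent sections become dependent have bounded height. This gives finiteness over number fields but not over $K^{\ab}$, which contains infinitely many numbers of bounded height.

\begin{theorem} \label{theorem::specialization}
Let $S$ be a smooth, geometrically irreducible curve over $K$, and let $A \rightarrow S$ be an abelian scheme with no isotrivial factor. For each $d \geq 1$, there exists some $c>0$ such that all but finitely many $d$-abelian points $s \in S(\IQbar)$ satisfy
\begin{equation} \label{equation::specialization}
\hh(P(s)) \geq c \cdot \hh_{\mathrm{gen}}(P) \cdot \max \{ 1, h(s) \} \quad \text{for all } P \in A(S_{\IQbar}).
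\end{equation}
In particular, the specialization map $A(S_{\IQbar}) \rightarrow A_s(\IQbar)$ is injective for all but finitely many $d$-abelian points $s$.
\end{theorem}

As an example, there are infinitely many $\lambda \in \IQbar$ for which the points with abscissa $2$ on $y^2=x(x-1)(x-\lambda)$ are torsion. By Theorem \ref{theorem::specialization}, only finitely many of them lie in a given field $K^{\ab}$. Moreover, only finitely many have a Galois group over $\IQ$ that contains an abelian subgroup of index at most $d$.

Our proofs start from the congruences of Amoroso and Zannier \cite{AZ1, AZ2} between an abelian point and one of its conjugates. The idea of applying equidistribution to such pairs of conjugates is taken from \cite{FP}, where it is combined with a classification of periodic curves. We apply equidistribution to the multiples of the pairs instead. Since the limit measure is invariant under torsion translations, the Frobenius morphism has to lift to an isogeny. The pairs thus lie on a Hecke correspondence, and a monodromy argument shows that $X$ has only finitely many of these. This last step is in the spirit of the work of Edixhoven and Yafaev \cite{EY} on the Andr\'e--Oort conjecture. The use of real linear combinations of sections in Theorem \ref{theorem::specialization} follows DeMarco and Mavraki \cite{DM2}.

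\section{Preliminaries}

Varieties are integral and quasi-projective. They need not be geometrically irreducible unless this is stated. A sequence of algebraic points is \emph{generic} if every proper closed subset contains only finitely many of its terms.

We use three elementary facts without further mention. A $d$-abelian point stays $d$-abelian if $K$ is enlarged. Its image under a $K$-morphism is $d$-abelian. Its preimages under a finite $K$-morphism with fibers of size at most $e$ are $de$-abelian.

\subsection{Congruences in abelian extensions}

Let $r$ be a positive integer. For points $a$ and $b$ of $\IP^M$ with coordinates in a non-archimedean valued field, we set
\begin{equation*}
\dist_r(a,b) = \frac{\max_{i,j} |a_i^r b_j - a_j^r b_i|}{\max_i |a_i|^r \cdot \max_j |b_j|}.
\end{equation*}
Thus $\dist_r(a,b)<1$ means that the reduction of $b$ arises from that of $a$ by raising the coordinates to the $r$-th power. The next lemma is a variant of the congruences in \cite{AZ1, AZ2}.

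\begin{lemma} \label{lemma::congruence}
Let $v$ be a place of $K$ with $K_v=\IQ_p$, and set $\rho = p^{-1/(d^3p^d)}$. Let $z$ be a $d$-abelian point of a $K$-variety. Then there exist number fields $L \supseteq K(z)$ and $L' \supseteq K$, two $K$-embeddings $j_1, j_2: L \rightarrow L'$, and some $r \in \{1,p,\dots,p^d\}$ with the following properties:
\begin{enumerate}
\item A proportion at least $d^{-2}$ of the $K$-embeddings $\kappa: L' \rightarrow \IQbar_p$ satisfy
\begin{equation*}
\dist_r(\kappa j_1(a), \kappa j_2(a)) \leq \rho \quad \text{for all $M$ and all } a \in \IP^M(L).
\end{equation*}
\item If $r=1$, then $j_1(z) \neq j_2(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $K'$ as in the definition, and set $L=K'(z)$ and $L_0 = L \cap (K')^{\ab}$. Then $[L:L_0] \leq d$. Fix a place $w \mid v$ of $K'$, and let $q \leq p^d$ be the size of its residue field. There are at least $[L:K]/d$ embeddings $\iota: L \rightarrow \IQbar_p$ over $K$ that induce $w$. Given such an $\iota$, we write $K'_w \subseteq E_0 \subseteq E$ for the closures of $\iota(K') \subseteq \iota(L_0) \subseteq \iota(L)$. We are going to choose $\sigma \in \Gal(L_0/K')$ and $r$ independently of $\iota$, and for each $\iota$ a $\IQ_p$-embedding $\Phi: E \rightarrow \IQbar_p$, such that
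\begin{equation} \label{equation::congruence}
\Phi \iota|_{L_0} = \iota \sigma \quad \text{and} \quad |\Phi(\alpha)-\alpha^r| \leq \rho \ \text{ for all } \alpha \in \mathcal{O}_E.
\end{equation}

Suppose first that $w$ is unramified in $L_0$. Let $\sigma$ be its Frobenius element and $r=q$. Let $\Phi$ be the restriction of any lifting of the $q$-power map to $\Gal(\IQbar_p/K'_w)$. The element $\Phi(\alpha)-\alpha^q$ has positive valuation and lies in $E \cdot \Phi(E)$. This field has degree at most $d^2$ over $E_0$, hence ramification index at most $d^3$ over $\IQ_p$. This proves (\ref{equation::congruence}).

Suppose now that $w$ has ramification index $e>1$ in $L_0$. As $L_0/K'$ is abelian, the ramification groups $G^u$ do not depend on the place above $w$. Let $m \geq 0$ be the largest integer with $G^m \neq 1$. We choose a non-trivial $\sigma \in G^m$ and set $r=1$. Local class field theory exhibits $G^m=G^m/G^{m+1}$ as a quotient of $U^m/U^{m+1}$, where $U^m$ denotes the $m$-th unit group of $K'_w$ (\cite[Chapter XV]{Serre}). Therefore $\# G^m \leq q$. By the Hasse--Arf theorem, the Herbrand function satisfies $\psi(m)+1 \geq [G^0:G^m] \geq e/q$. Since $G^m=G_{\psi(m)}$, we obtain
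\begin{equation*}
|\sigma(\alpha)-\alpha| \leq p^{-1/(dq)} \quad \text{for all } \alpha \in \mathcal{O}_{E_0}.
\end{equation*}
Write $\mathcal{O}_E=\IZ_p[\theta]$, and let $f$ be the minimal polynomial of $\theta$ over $E_0$. Then $\deg f \leq d$ and $|f^\sigma(\theta)| \leq p^{-1/(dq)}$. Hence $f^\sigma$ has a root $\theta'$ with $|\theta'-\theta| \leq p^{-1/(d^2q)}$. The extension $\Phi$ of $\sigma$ that sends $\theta$ to $\theta'$ satisfies (\ref{equation::congruence}).

The pairs $(\iota,\iota')$ of $K$-embeddings $L \rightarrow \IQbar_p$ with $\iota'|_{L_0}=\iota\sigma$ are the $\IQbar_p$-points of the \'etale $K$-algebra $L \otimes_{\sigma, L_0} L$. There are at most $d[L:K]$ of them, and we have just constructed at least $[L:K]/d$ pairs of the form $(\iota,\Phi\iota)$. On some field factor $L'$ of this algebra, these pairs have proportion at least $d^{-2}$. Let $j_1, j_2$ be the two natural maps $L \rightarrow L'$. Assertion (1) follows from (\ref{equation::congruence}) after dividing the coordinates of $\iota(a)$ by one of maximal absolute value. If $r=1$, then $j_1$ and $j_2$ agree on $K'$ but not on $L=K'(z)$. This gives (2).
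\end{proof}

\subsection{The universal family} \label{subsection::universal}

We assume that $K$ contains the third roots of unity. The universal family $\UA_g \rightarrow \mathcal{A}_g$ is then defined over $\mathcal{O}_K[1/3]$, and we fix an immersion $\UA_g \hookrightarrow \IP^M$ over this ring. Let $v \nmid 3$ be a place with residue field $\IF_p$, and let $r$ be a power of $p$. Raising coordinates to the $r$-th power is an endomorphism $F$ of the fiber of $\UA_g$ at $v$. It restricts on each polarized abelian variety $(B,\lambda)$ of the family to the relative Frobenius $B \rightarrow B^{(r)}$. This is an isogeny with $F^\ast \lambda^{(r)} = r \lambda$.

Let $V=\IR^{2g}$ carry its standard symplectic form. We regard the Siegel space $\mathcal{H}_g$ as the set of complex structures $J$ on $V$ that are polarized by this form. The universal cover of $\UA_g(\IC)$ is $\mathcal{D}=\mathcal{H}_g \times V$, and the projection $\mathcal{D} \rightarrow V$ is the Betti map. The group $G=\GSp(V)^+ \ltimes V$ acts holomorphically on $\mathcal{D}$ by
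\begin{equation*}
(\gamma,w) \cdot (J,b) = (\gamma J \gamma^{-1}, \gamma b + w).
\end{equation*}
Its subgroup $G_1=\Sp(V) \ltimes V$ acts properly and contains the covering group $\Gamma = \Gamma(3) \ltimes \IZ^{2g}$. Pulling back the symplectic form along the Betti map, we obtain the Betti form $\omega$. It is a semi-positive $(1,1)$-form that is positive along the fibers, and an element of $G$ multiplies it by the similitude factor. A subvariety $X$ of dimension $n$ is non-degenerate if and only if $\omega^n$ does not vanish identically on $X^{\sm}(\IC)$.

After shrinking the base, passing to a finite cover and applying an isogeny, every abelian scheme $A \rightarrow S$ of relative dimension $g$ is a pullback of $\UA_g$. For a subvariety $X \subset A$ dominating $S$, we write $\delta(X)$ for the dimension of its image in $\UA_g$. This number does not depend on the choices made, since isogeny classes are countable. We need the following case of a theorem of Gao \cite[Theorem 1.1]{Gao}. If $X$ is generating and degenerate, then after a finite base change there is an abelian subscheme $B \subset A$, of relative dimension $g_B$, such that the image $X/B$ of $X$ in $A/B$ satisfies
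\begin{equation} \label{equation::gao}
\delta(X/B) < \dim X - g_B.
\end{equation}

\subsection{Equidistribution} \label{subsection::equidistribution}

Let $Z$ be a smooth $K$-variety of dimension $n$, and let $A \rightarrow Z$ be an abelian scheme with a symmetric, relatively ample line bundle. Our reference for adelic line bundles is the book of Yuan and Zhang \cite{YZ}. By \cite[Section 6.1]{YZ}, each section $P \in A(Z)$ gives a nef adelic line bundle $\overline{L}_P$ on $Z$, which depends quadratically on $P$. Its height function is $\hh_P(z)=\hh(P(z))$. Its curvature $\omega_P$ on $Z(\IC)$ is the pullback of the Betti form, up to a positive constant. For each place $v$ of $K$, there is a positive measure $c_1(\overline{L}_P)^n_v$ on the Berkovich space $Z_v^{\an}$. Its total mass is the geometric self-intersection number $\deg(P)$ of $\overline{L}_P$ (\cite[Lemma 5.4.4]{YZ}). In particular, this mass is finite and independent of $v$. If $Z$ is a curve, then $\deg(P)=\hh_{\mathrm{gen}}(P)$.

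All these objects depend polynomially on $P$. They therefore extend to \emph{real sections} $x \in A(Z) \otimes \IR$. We call $x$ non-degenerate if $\omega_x^n$ does not vanish identically. In this case $\deg(x)>0$, and
\begin{equation*}
\mu_{x,v} = \deg(x)^{-1} \, c_1(\overline{L}_x)_v^n
\end{equation*}
is a probability measure. A sequence $(z_i)$ in $Z(\IQbar)$ is called \emph{small for $x$} if it is generic, if $\hh_x(z_i) \rightarrow 0$, and if $x$ is a real linear combination of sections $P$ for which $\hh_P(z_i)$ stays bounded. For $z \in Z(\IQbar)$, let $\delta_z$ be the average of the Dirac measures on $Z_v^{\an}$ given by the $K$-embeddings $K(z) \rightarrow \overline{K}_v$.

\begin{lemma} \label{lemma::equidistribution}
Let $x$ be a non-degenerate real section and $v$ a finite place. If $(z_i)$ is small for $x$, then $\delta_{z_i}$ converges weakly to $\mu_{x,v}$.
\end{lemma}

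\begin{proof}
For an ordinary section, this is \cite[Theorem 6.2.3]{YZ}; the archimedean analogue is due to K\"uhne \cite{Kuehne1}. The usual variational argument extends to real sections as follows. Let $\varphi$ be a model function at $v$ on a projective closure of $Z$, and write the associated metrized trivial bundle $\mathcal{O}(\varphi)$ as a difference of two nef adelic line bundles. Its height function is $\kappa \int \varphi \, \delta_z$ with a constant $\kappa>0$. Let $x'$ be close to $x$ and a rational linear combination of the sections $P$ from the definition of smallness. Let $\overline{N}$ be the sum of $\overline{L}_{x'}$ and a bundle of constant height $1$ pulled back from $\mathcal{O}_K$. For small rational $\tau$ of either sign, the arithmetic Siu inequality \cite[Theorem 5.2.2]{YZ} yields
\begin{equation*}
\widehat{\vol}(\overline{N}+\tau \mathcal{O}(\varphi)) \geq \overline{N}^{n+1} + (n+1) \tau \, \overline{N}^n \cdot \mathcal{O}(\varphi) - O(\tau^2).
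\end{equation*}
The error term consists of intersection numbers that are polynomials in $x'$, so it is uniform for $x'$ near $x$. By \cite[Lemma 5.3.4]{YZ}, the essential minimum is at least the arithmetic volume divided by $(n+1)\deg(x')$. As $\overline{L}_{x'}^{n+1} \geq 0$, we obtain
\begin{equation*}
\liminf_{i \rightarrow \infty} \left( \hh_{x'}(z_i) + \tau \kappa \int \varphi \, \delta_{z_i} \right) \geq \tau \kappa \int \varphi \, \mu_{x',v} - C\tau^2
\end{equation*}
with $C$ independent of $x'$. For $x' \rightarrow x$, the numbers $\hh_{x'}(z_i)$ tend to $\hh_x(z_i)$ uniformly in $i$. The inequality thus holds for $x$ as well. Letting $\tau$ tend to $0$ from both sides, we get $\int \varphi \, \delta_{z_i} \rightarrow \int \varphi \, \mu_{x,v}$. Model functions are dense among continuous functions, which proves the lemma.
\end{proof}

\subsection{Gauss points}

We keep the above notation and assume that $Z$ is geometrically irreducible. For almost all $v$, the fiber at $v$ of a given model of $Z$ over $\mathcal{O}_K$ is integral. The local ring at its generic point is then a discrete valuation ring and defines the \emph{Gauss point} $\xi_v \in Z_v^{\an}$. Two models give the same Gauss point for almost all $v$.

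\begin{lemma} \label{lemma::gauss}
Let $x$ be a non-degenerate real section and $c>0$. Then $\mu_{x,v}(\{\xi_v\}) \geq 1-c$ for all but finitely many $v$.
\end{lemma}

\begin{proof}
The measure $c_1(\overline{L}_x)^n_v$ is a polynomial in $x$. It can be interpolated from its values at finitely many ordinary sections, whose masses do not depend on $v$. It is therefore continuous in $x$ for the total variation norm, uniformly in $v$. So we may assume that $x$ is rational. By definition, a nef bundle becomes strongly nef after adding an arbitrarily small multiple of a fixed strongly nef bundle. By the same continuity argument, it suffices to prove the assertion for a strongly nef bundle $\overline{N}$ of positive geometric degree.

Such a bundle is a limit of nef hermitian $\IQ$-line bundles $\mathcal{N}_j$ on projective models $\mathcal{Z}_j$ of a fixed quasi-projective model $\mathcal{U}$ of $Z$. We may assume that $\mathcal{Z}_{j+1}$ dominates $\mathcal{Z}_j$. Convergence implies that there are a Cartier divisor $\mathcal{E}$ on $\mathcal{Z}_0$ and positive rational numbers $\epsilon_j \rightarrow 0$ such that, for $i \geq j$, the bundle $\mathcal{N}_i-\mathcal{N}_j+\epsilon_j \mathcal{E}$ is represented by an effective divisor supported outside $\mathcal{U}$. Choose an ample line bundle $\mathcal{M}$ on $\mathcal{Z}_0$ such that $\mathcal{M}-\mathcal{E}$ is ample.

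Fix $j$. For almost all $v$, the fibers of $\mathcal{U}$ and $\mathcal{Z}_j$ at $v$ are integral. Let $W_i$ be the closure in $\mathcal{Z}_i$ of the fiber of $\mathcal{U}$. For $i \geq j$, Siu's inequality gives
\begin{equation*}
(\mathcal{N}_i|_{W_i})^n = \vol(\mathcal{N}_i|_{W_i}) \geq \vol((\mathcal{N}_j-\epsilon_j\mathcal{M})|_{W_j}) \geq \mathcal{N}_{j,K}^n - n \epsilon_j \, \mathcal{N}_{j,K}^{n-1} \cdot \mathcal{M}_K.
\end{equation*}
The left-hand side is the mass of $c_1(\mathcal{N}_i)_v^n$ at $\xi_v$. These measures converge weakly to $c_1(\overline{N})^n_v$, so that the right-hand side also bounds the mass of $c_1(\overline{N})^n_v$ at $\xi_v$ from below. This bound is independent of $v$ and tends to the total mass as $j \rightarrow \infty$.
\end{proof}

\section{Abelian points of small height}

\subsection{Hecke correspondences}

Let $X \subset \UA_g$ be a subvariety, and let $Y \subset X \times X$ be a closed subvariety dominating both factors. The generic point of $Y$ yields two principally polarized abelian varieties $(A',\lambda')$ and $(A'',\lambda'')$ together with points $P'$ and $P''$ on them. We call $Y$ a \emph{Hecke correspondence of $X$} if there are an isogeny $f: A' \rightarrow A''$ and an integer $a \geq 1$ such that
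\begin{equation} \label{equation::hecke}
f(P') = a P'' \quad \text{and} \quad f^\ast \lambda'' \in \IQ \cdot \lambda'.
\end{equation}

\begin{lemma} \label{lemma::hecke}
Let $X$ be as in Theorem \ref{theorem::main} and of dimension $n \geq 1$. Then $X_\IC$ has only finitely many Hecke correspondences.
\end{lemma}

\begin{proof}
Let $\widetilde{X}$ be an irreducible component of the preimage of $X(\IC)$ in $\mathcal{D}$. Its stabilizer $\Theta$ in $G$ is a closed subgroup, and $\Gamma_X = \Gamma \cap \Theta$ is the image of the fundamental group of $X^{\sm}(\IC)$. Let $\Theta'$ be the normal subgroup of $\Theta$ that fixes $\widetilde{X}$ pointwise. Our aim is to show that $\Gamma_X \Theta'$ has finite index in $\Theta$.

We begin with the monodromy. Let $\mathbf{M}$ be the Zariski closure of $\Gamma_X$ in $G_1$, and set $W=\mathbf{M} \cap V$. This is a rational subspace of $V$. The group $\mathbf{M}$ is the algebraic monodromy group of the variation of mixed Hodge structures attached to the tautological section $P$ of the abelian scheme $A$ induced on $X^{\sm}$. By Andr\'e's theorem \cite[Theorem 1]{Andre}, its identity component is normal in the generic Mumford--Tate group. Hence $W$ is a subvariation of Hodge structures and corresponds to an abelian subscheme $B \subset A$. The quotient $\mathbf{M}/W$ is the algebraic monodromy group of $A$, which is reductive by \cite[Th\'eor\`eme 4.2.6]{Deligne}. Its affine action on $V/W$ has therefore a rational fixed point. This means that a non-zero multiple of the image of $P$ in $A/B$ has a single-valued logarithm. This multiple is then divisible by every integer in $(A/B)(\IC(X))$. By the Lang--N\'eron theorem \cite[Chapter 6]{Lang}, it lies in the constant part of $A/B$. As $X$ is generating, $A/B$ is isogenous to a constant abelian scheme. We conclude that every complex structure $J$ occurring on $\widetilde{X}$ preserves the decomposition $V=W \oplus W^\perp$, and that its restriction to $W^\perp$ does not depend on $J$.

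We next prove that $\Theta'$ contains the identity component of $\Theta$. Let $Z \subset X^{\sm}$ be a smooth dense open subset of an irreducible component of a general fiber of $X \rightarrow \mathcal{A}_g$. Since the stabilizer is finite, no non-zero constant vector field is tangent to $Z$. In particular, $\Lie(\Theta) \cap V=0$. The subalgebra $\Lie(\Theta)$ is normalized by $\Gamma_X$, hence by $\mathbf{M}$ and by $W$. Let $(u,w) \in \Lie(\Theta)$. Conjugation by $w' \in W$ changes this element by $(0,-uw')$, so that $uW=0$.

Now let $(J,b) \in \widetilde{X}$ and $t \in \IR$. The complex structure $e^{tu}Je^{-tu}$ occurs on $\widetilde{X}$. It agrees with $J$ on $W$ because $uW=0$, and on $W^\perp$ by the above. It thus equals $J$. The vector field $b \mapsto ub+w$ of $(u,w)$ is therefore tangent to the fibers of $\widetilde{X} \rightarrow \mathcal{H}_g$. Let $\widetilde{Z} \subset \widetilde{X}$ be a connected component of the preimage of $Z$, and let $B_Z$ be the abelian subvariety generated by $Z-Z$. Then $\widetilde{Z}$ lies in a translate of $\Lie(B_Z)$. The image of $\pi_1(Z)$ has finite index in $H_1(B_Z,\IZ)$ and lies in $\Gamma_X \cap V$, whence $\Lie(B_Z) \subseteq W$. Our vector field is consequently constant on $\widetilde{Z}$, and so it is zero there. As $Z$ was general, it vanishes on $\widetilde{X}$. This proves the claim.

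Since $\omega^n$ is not identically zero on $\widetilde{X}$, we have $\Theta' \subset G_1$. The discrete group $\Delta = (\Theta \cap G_1)/\Theta'$ acts faithfully and properly on $\widetilde{X}$, preserving the measure $\omega^n$. There is hence an open set $U \subset \widetilde{X}$ of positive measure whose $\Delta$-translates are pairwise disjoint. We infer that
\begin{equation*}
[\Delta:\Gamma_X] \int_U \omega^n \leq \int_{X^{\sm}(\IC)} \omega^n < \infty.
\end{equation*}
Thus $\Gamma_X$ has finite index in $\Delta$, and the fundamental domains of $\Delta$ have finite positive measure. An element of $\Theta$ with similitude factor $\nu$ normalizes $\Delta$. It therefore maps a fundamental domain to a fundamental domain, while it multiplies the measure by $\nu^n$. This forces $\nu=1$. So $\Theta \subset G_1$, and $\Gamma_X\Theta'$ has finite index in $\Theta$.

Finally, let $Y$ be a Hecke correspondence. Lift a small neighborhood of a general point of $Y(\IC)$ to $\widetilde{X} \times \widetilde{X}$. By (\ref{equation::hecke}), the lift lies in the graph of an element $\theta \in G$ whose linear part is the action of $a^{-1}f$ on homology. As $Y$ dominates $X$, the element $\theta$ maps a non-empty open subset of $\widetilde{X}$ into $\widetilde{X}$. Irreducibility gives $\theta \in \Theta$, and $Y$ is the Zariski closure of the image of $\{ (z,\theta z) \mid z \in \widetilde{X} \}$. This image depends only on the coset $\Gamma_X \Theta' \theta$.
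\end{proof}

\subsection{Pairs of conjugates}

Theorems \ref{theorem::main} and \ref{theorem::specialization} both follow from the next statement.

\begin{proposition} \label{proposition::main}
Let $X$ be a smooth, geometrically irreducible $K$-variety of positive dimension, and let $A \rightarrow X$ be a principally polarized abelian scheme with level $3$ structure. Let $x=t_1P_1+\cdots+t_kP_k$ be a non-degenerate real section, where $P_1,\dots,P_k \in A(X)$ and $t_1,\dots,t_k \in \IR$ are linearly independent over $\IQ$. Assume that the morphism $X \rightarrow \UA_g$ defined by $P_1$ is generically finite and that the closure of its image satisfies the hypotheses of Theorem \ref{theorem::main}. Then, for any $d$, no sequence of $d$-abelian points is small for $x$.
\end{proposition}

\begin{proof}
Assume that $(x_i)$ is such a sequence, and set $c=1/(2d^2)$. We embed $X$ into a projective space and use its closure over $\mathcal{O}_K$ as a model. Given a subvariety $Y \subset X \times X$, we write $\phi', \phi'': Y \rightarrow X$ for the projections and mark pullbacks along them by one or two primes.

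\smallskip
\emph{Step 1: The choice of a prime.} Let $\mathcal{Y}$ be the set of closed $K$-subvarieties $Y \subset X \times X$ such that $\phi'$ and $\phi''$ are dominant and generically finite, and such that $P_1'$ and $P_1''$ satisfy a relation (\ref{equation::hecke}) at the generic point. This set is finite by Lemma \ref{lemma::hecke}, because $X \rightarrow \UA_g$ is generically finite. For each $Y \in \mathcal{Y}$, choose a non-constant function $u_Y \in K(X)$ such that $u_Y' \neq u_Y''$ on $Y$ unless $Y$ is the diagonal. Choose further a polynomial $R_Y \in \mathcal{O}_K[T_1,T_2]$, irreducible over $K$, with $R_Y(u_Y',u_Y'')=0$. If $Y$ is not the diagonal, then $R_Y(T,T) \neq 0$.

There are infinitely many places $v$ with $K_v=\IQ_p$. Using Lemma \ref{lemma::gauss}, we fix one with $p>3$ whose Gauss point $\xi \in X_v^{\an}$ has the following properties:
\begin{itemize}
\item[(a)] $\mu_{x,v}(\{\xi\}) \geq 1-c$, and the modular map $X \rightarrow \mathcal{A}_g$ extends over the valuation ring of $\xi$.
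\item[(b)] Each $u_Y$ is integral at $\xi$, with residue transcendental over $\IF_p$.
\item[(c)] Each $R_Y$ has degree less than $p$ and is non-zero modulo $v$. If $Y$ is not the diagonal, then $R_Y(T,T)$ is also non-zero modulo $v$.
\end{itemize}
Let $Y \in \mathcal{Y}$, let $r$ be a power of $p$, and let $\eta \in Y_v^{\an}$ satisfy $\phi'(\eta)=\xi$. Then
\begin{equation} \label{equation::exclusion}
\dist_r(\phi',\phi'')<1 \text{ at } \eta \quad \Longrightarrow \quad r=1 \text{ and $Y$ is the diagonal.}
\end{equation}
Indeed, the residue of $u_Y''$ at $\eta$ is the $r$-th power of the residue of $u_Y'$. By (b), the polynomial $R_Y(T,T^r)$ vanishes modulo $v$, and (c) leaves only the stated possibility.

\smallskip
\emph{Step 2: The pairs.} Apply Lemma \ref{lemma::congruence} to each $x_i$ and set $y_i=(j_1(x_i),j_2(x_i))$. After passing to a subsequence, $r$ is independent of $i$ and $(y_i)$ is generic in a closed $K$-subvariety $Y \subset X \times X$. Both coordinates of $y_i$ are conjugates of $x_i$, so that $Y$ dominates both factors. If $r=1$, then $Y$ is not the diagonal. We show below that $Y \in \mathcal{Y}$ and that the hypothesis of (\ref{equation::exclusion}) holds at some point above $\xi$. This is the desired contradiction.

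\smallskip
\emph{Step 3: Their multiples.} For $m \in \IZ^k$, set $Q_m=\sum_j m_j (P_j',P_j'')$. The Zariski closure of these points in the generic fiber of $A' \times A''$ is an algebraic subgroup. Let $H$ be its identity component and $e$ its number of components. Replacing $Y$ by a smooth dense open subset, we extend $H$ to an abelian subscheme of $A' \times A''$ over $Y$. Write $g_H$ for its relative dimension. The multiples of $P_1$ are dense in the generic fiber of $A$, so that $H$ surjects onto both $A'$ and $A''$.

For $\epsilon>0$, let $\Sigma_\epsilon$ be the set of $m \in \IZ^k$ at distance less than $\epsilon$ from the line $\IR t$, where $t=(t_1,\dots,t_k)$. By Kronecker's theorem, $\IZ^k$ has dense image in the connected group $\IR^k/\IR t$. It follows that $\Sigma_\epsilon$ generates $\IZ^k$. The Zariski closures of the sets $\{ eQ_m \mid m \in \Sigma_\epsilon\}$ in the generic fiber become stationary as $\epsilon \rightarrow 0$. The limit is a subgroup because $\Sigma_\epsilon-\Sigma_\epsilon \subseteq \Sigma_{2\epsilon}$. It therefore contains all $eQ_m$ and equals $H$. In other words, the sections $eQ_m$, $m \in \Sigma_\epsilon$, are Zariski dense in $H$ for every $\epsilon$.

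As the $t_j$ are linearly independent over $\IQ$, every rational subspace of $A(X) \otimes \IR$ containing $x$ contains all $P_j$. The heights $\hh_{P_j}(x_i)$ are thus bounded. Together with $\hh_x(x_i) \rightarrow 0$, this gives
\begin{equation*}
\limsup_{i \rightarrow \infty} \hh(eQ_m(y_i)) \leq C\epsilon^2 \quad \text{for } m \in \Sigma_\epsilon,
\end{equation*}
with $C$ independent of $m$ and $\epsilon$. The $K$-variety $H$ has only countably many closed subsets. By a diagonal argument, we can hence choose $m(i) \in \IZ^k$ such that the points $z_i=eQ_{m(i)}(y_i)$ form a generic sequence in $H$ and satisfy $\hh(z_i) \rightarrow 0$.

Write $z=(z',z'')$ for the tautological section of $A' \times A''$ over $H$. We have shown that $(z_i)$ is small for the real section $(z,x',x'')$ of $(A' \times A'')^2$. This real section is non-degenerate. In fact, $\omega_x$ is positive definite outside a proper real-analytic subset of $X(\IC)$. Since $Y$ dominates both factors, $\omega_{x'}+\omega_{x''}$ is positive definite at a general point of $Y(\IC)$. In addition, $\omega_z$ is semi-positive, and positive along the fibers of $H \rightarrow Y$.

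\smallskip
\emph{Step 4: Torsion translations.} Let $\ell \neq p$ be a prime with $\ell>1/c$. Choose a connected finite \'etale cover of $Y$ over which $H[\ell]$ becomes constant, and let $\widetilde{H}$ be the pullback of $H$. We lift each $z_i$ to a point $\widetilde{z}_i$ of $\widetilde{H}$. By Lemma \ref{lemma::equidistribution}, the measures $\delta_{\widetilde{z}_i}$ converge to a probability measure $\mu$ on $\widetilde{H}_v^{\an}$. Translating $(\widetilde{z}_i)$ by a torsion section, we get another small sequence and hence the same limit. Thus $\mu$ is invariant under $H[\ell]$.

We regard $z'$ and $z''$ as morphisms to $\UA_g \subset \IP^M$. Let $\mathcal{B} \subset \widetilde{H}_v^{\an}$ be the set of points that map to $\xi$ under $\phi'$ and satisfy
\begin{equation} \label{equation::closedset}
\dist_r(\phi',\phi'') \leq \rho \quad \text{and} \quad \dist_r(z',z'') \leq \rho.
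\end{equation}
The two coordinates of $z_i$ are the images under $j_1$ and $j_2$ of one $K(x_i)$-rational point of $\UA_g$. By Lemma \ref{lemma::congruence}, the closed set defined by (\ref{equation::closedset}) has mass at least $2c$ for each $\delta_{\widetilde{z}_i}$, and therefore also for $\mu$. The image of $\mu$ under $\phi'$ is the limit $\mu_{x,v}$ of the measures $\delta_{x_i}$. Using (a), we obtain $\mu(\mathcal{B}) \geq c$. By invariance,
\begin{equation*}
\int \# \{ \tau \in H[\ell] \mid \zeta+\tau \in \mathcal{B} \} \, d\mu(\zeta) \geq c \, \ell^{2g_H}.
\end{equation*}
Choose $\zeta$ at which the integrand is at least $c\,\ell^{2g_H}$, and let $\eta_\ell$ be its image in $Y_v^{\an}$. Then $\phi'(\eta_\ell)=\xi$, and the first inequality in (\ref{equation::closedset}) holds at $\eta_\ell$.

By (a), $A'$ has good reduction at $\eta_\ell$. The second inequality in (\ref{equation::closedset}) shows that $A''$ has good reduction as well, namely the image under $F$ of the reduction of $A'$. It also shows that the points of $\mathcal{B}$ above $\eta_\ell$ reduce into the graph of $F$. Consequently, the points of $H[\ell]$ that reduce into this graph form a subgroup with at least $c\,\ell^{2g_H}$ elements. Its index is a power of $\ell$ and smaller than $\ell$. Denoting reduction by a bar, we conclude that
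\begin{equation} \label{equation::graph}
\overline{\tau''} = F(\overline{\tau'}) \text{ at } \eta_\ell \quad \text{for all } (\tau',\tau'') \in H[\ell].
\end{equation}

\smallskip
\emph{Step 5: The isogeny.} Reduction is injective on $\ell$-torsion. Hence (\ref{equation::graph}) implies that $H[\ell] \rightarrow A'[\ell]$ is injective. So $g_H=g$, and both projections $H \rightarrow A'$ and $H \rightarrow A''$ are isogenies. There are thus an isogeny $f: A' \rightarrow A''$ and an integer $a \geq 1$ such that $f(b')=ab''$ for all $(b',b'') \in H$. Multiplying both by $e$, we may assume that $f(P_1')=aP_1''$.

An abelian variety isogenous to $A'$ is defined over the algebraic closure of $(\phi')^\ast K(X)$, and so are its polarizations, its level structures and its homomorphisms from $A'$. The point of $\UA_g$ given by $P_1''$ is therefore algebraic over this field. As $X \rightarrow \UA_g$ is generically finite, it follows that $\dim Y=\dim X$. In particular, only finitely many points of $Y_v^{\an}$ lie above $\xi$, and these are discrete valuations of $K(Y)$. One of them, say $\eta$, equals $\eta_\ell$ for infinitely many $\ell$.

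For each such $\ell$, the map $H[\ell] \rightarrow A'[\ell]$ is bijective. By (\ref{equation::graph}), the reduction $\overline{f}$ of $f$ at $\eta$ agrees with $aF$ on the $\ell$-torsion. Hence $\overline{f}=aF$. Reduction of homomorphisms being faithful, we deduce $f^\ast\lambda''=a^2r\lambda'$. This shows that $Y \in \mathcal{Y}$. Since $\dist_r(\phi',\phi'') \leq \rho<1$ at $\eta$, the implication (\ref{equation::exclusion}) contradicts Step 2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem::main}]
If $X$ is a point, then it is not torsion and has positive height. Let $\dim X \geq 1$. If the assertion fails, then $X$ contains a generic sequence of $d$-abelian points whose heights tend to zero, because it has only countably many closed subsets. This contradicts Proposition \ref{proposition::main}, applied with $k=1$ to the tautological section over $X^{\sm}$.
\end{proof}

\section{Proof of Theorem \ref{theorem::bogomolov}}

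Take a counterexample for which $g$ is minimal, allowing $K$ and $d$ to vary. As above, $X$ contains a generic sequence of $d$-abelian points whose heights tend to zero. Up to increasing $d$, the existence of such a sequence is preserved by each of the following operations:
\begin{itemize}
\item shrinking $S$, or passing to a finite cover of $S$ and a dominant component of the pullback of $X$;
\item taking the image of $X$ under a surjective homomorphism of abelian schemes;
\item taking the closure of the image of $X$ under a modular map $A \rightarrow \UA_g$.
\end{itemize}
Here we use that a homomorphism increases N\'eron--Tate heights at most by a constant factor, whichever relatively ample bundles are chosen. These operations also preserve the property of being generating and the absence of isotrivial factors, and they do not increase $\dim X$. We may thus assume that $X \subset \UA_g$ and that $S$ is its image in $\mathcal{A}_g$. By Theorem \ref{theorem::main}, $X$ is degenerate or has infinite stabilizer.

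Suppose that $X$ is degenerate, and let $B$ be as in (\ref{equation::gao}). We have $B \neq 0$ because $\delta(X)=\dim X$, and $g_B<\dim X \leq g$ because $\delta(X/B) \geq 0$. The image of $X/B$ in $\UA_{g-g_B}$ has dimension less than $g-g_B$. It is therefore a counterexample of type (1) with $1 \leq g-g_B<g$, which contradicts minimality.

Suppose now that the stabilizer is infinite. After a finite base change, the generic fiber of $X$ is geometrically irreducible and stable under a non-zero abelian subscheme $B$. If $B=A$, then $\dim X = g+\dim S$. This is only possible in case (2) with $S$ a point, but then $A$ is isotrivial. Hence $B \neq A$. Since $\dim(X/B)=\dim X-g_B$, the subvariety $X/B \subset A/B$ satisfies the same hypothesis (1) or (2) as $X$. This contradicts minimality again. \qed

\section{Proof of Theorem \ref{theorem::specialization}}

By the Lang--N\'eron theorem, the group $\Lambda=A(S_{\IQbar})$ is finitely generated and $\hh_{\mathrm{gen}}$ is positive definite on $\Lambda \otimes \IR$ (\cite[Chapter 6]{Lang}). We enlarge $K$ so that all sections are defined over it. Each $s \in S(\IQbar)$ gives a quadratic form $x \mapsto \hh_x(s)$ on $\Lambda \otimes \IR$. By \cite[Theorems A and B]{Silverman}, its coefficients are $O(\max\{1,h(s)\})$, and its quotient by $h(s)$ tends to $\hh_{\mathrm{gen}}$ as $h(s) \rightarrow \infty$. In particular, there is some $h_0$ such that (\ref{equation::specialization}) holds with $c=1/2$ whenever $h(s) \geq h_0$.

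Assume that the first assertion of the theorem is false. We then find distinct $d$-abelian points $s_i$ with $h(s_i)<h_0$, and elements $x_i \in \Lambda \otimes \IR$ with $\hh_{\mathrm{gen}}(x_i)=1$ and $\hh_{x_i}(s_i) \rightarrow 0$. After passing to a subsequence, $x_i$ converges to some $x \neq 0$. The quadratic forms at the points $s_i$ have bounded coefficients, so that $\hh_x(s_i) \rightarrow 0$. Thus $(s_i)$ is small for $x$.

Write $x=t_1P_1+\cdots+t_kP_k$ with non-torsion sections $P_j$ and real numbers $t_j$ that are linearly independent over $\IQ$. We replace $S$ by a finite cover of a dense open subset and lift the points $s_i$, increasing $K$ and $d$ accordingly. In this way, we can arrange that $A$ has a principally polarized quotient $A_0$ with level $3$ structure and geometrically simple generic fiber, in which the image of $P_1$ is not torsion. Let $x_0$ be the image of $x$ in $A_0(S) \otimes \IR$. It is non-zero by the linear independence of the $t_j$. Hence $\deg(x_0)=\hh_{\mathrm{gen}}(x_0)>0$, which means that $x_0$ is non-degenerate. The sequence $(s_i)$ is small for $x_0$.

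As $A_0$ is not isotrivial, the image of $P_1$ defines a generically finite morphism from $S$ to a curve in the universal family, and this curve has finite fibers over the moduli space. It thus has finite stabilizer. It is generating because the generic fiber of $A_0$ is simple, and non-degenerate because the image of $P_1$ has positive height $\hh_{\mathrm{gen}}$. This contradicts Proposition \ref{proposition::main} and proves (\ref{equation::specialization}).

By (\ref{equation::specialization}), the kernel of the specialization map consists of torsion sections. Since $A[m] \rightarrow S$ is \'etale for every $m \geq 1$, this kernel is trivial. \qed

\end{document}
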